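\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,parskip}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\def\R{\mathbb R}
\def\dif{\partial}
\def\al{\alpha}
\def\ga{\gamma}
\def\la{\lambda}
\def\ep{\epsilon}

\title{Non-smooth sub-Riemannian geodesics at a spectral transition of the characteristic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study length minimizers of rank two sub-Riemannian structures near a point where the linearized characteristic field changes spectral type. A nondegenerate transition is shown to produce a minimizer which is $C^{1,1/2}$ and no better. Thus minimizers need not be $C^2$, already for a polynomial structure on $\R^3$. This failure is stable in every dimension $n\geq4$ and generic for $n\geq 8$. For each $0<\al<1$ we also construct, in a Carnot group, a minimizer whose exact regularity at an interior point is $C^{1,\al}$.
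\end{abstract}

Key words and phrases: sub-Riemannian geodesic, abnormal extremal, regularity, spectral transition, Carnot group.

AMS 2020 classification: Primary: 53C17; Secondary: 49K21, 49N60.

\section{Introduction}

The regularity problem for sub-Riemannian geodesics took its present form in the 1990s, with the papers of Montgomery \cite{Mo} and of Liu and Sussmann \cite{LS}. They showed that a shortest horizontal curve can be an abnormal extremal which does not solve the geodesic equation. The minimizers they found are smooth, but the argument that gives smoothness in Riemannian geometry no longer applies. How regular a minimizer must be became one of the main questions of the subject, see \cite{Ag,Mt2}.

To be specific, let $\Delta$ be a rank two distribution on an $n$-dimensional manifold $M$, let $g$ be a metric on $\Delta$ and let $X_1,X_2$ be a local frame. All data are $C^\infty$. A Lipschitz curve is horizontal if it is tangent to $\Delta$ almost everywhere, and it is a minimizer if no horizontal curve with the same endpoints is shorter. For a word $I=i_1\cdots i_l$ in the letters $1,2$ put
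\[
X_I=[X_{i_1},[\dots,[X_{i_{l-1}},X_{i_l}]]],\qquad h_I(\la)=\langle\la,X_I\rangle,\quad \la\in T^*M.
\]
Abnormal extremals lie in $\{h_1=h_2=h_{12}=0\}$. There they follow the characteristic field $h_{212}\vec h_1-h_{112}\vec h_2$ as long as it does not vanish. Its zero set is
\[
\Sigma=\{h_1=h_2=h_{12}=h_{112}=h_{212}=0\}.
\]
The matrix $S=(h_{ij12})_{1\leq i,j\leq2}$ is symmetric by Jacobi's identity. At a point of $\Sigma$ the linearized field acts on $(h_{112},h_{212})$ with eigenvalues $\pm\sqrt{-\theta}$, where
\begin{equation}
\theta=\det S.
\end{equation}
So a real pair of eigenvalues turns into an imaginary pair when $\theta$ changes sign.

Several positive results are known. Minimizers have no corners \cite{LM,HL}. They are $C^1$ in rank two and step at most four \cite{BCJPS}, where the matrix $S$ is the main tool, and for analytic structures in dimension three \cite{BFPR}. In a class of rank two Carnot groups there is a $C^{1,\delta}$ result \cite{Mt1}. For generic distributions of rank at least three there are no nontrivial abnormal minimizers, so that all minimizers are smooth \cite{AG,CJT}.

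The first non-smooth minimizer was found by Chitour, Jean, Monti, Rifford, Sacchelli, Sigalotti and Socionovo \cite{C+}. It is $C^2$ but not $C^3$. Socionovo \cite{So} showed that in a natural family containing this example the regularity cannot drop below $C^2$. Interior singularities, branching and examples in Carnot groups were obtained in \cite{RSS}. These examples rest on structures of a very special form. To our knowledge it has remained open whether all minimizers are $C^2$, whether they all share some H\"older exponent for the derivative, and whether smoothness holds generically in rank two as it does in higher rank.

We answer all three questions in the negative. The starting point comes from the theory of hyperbolic operators. Bernardi and Nishitani \cite{BN} study a symbol whose Hamilton map changes spectral type along its manifold of critical points. They describe the transition by a scalar function and put the symbol in normal form. Then, following \cite[Chapter 3]{Ni}, they rescale the Hamilton system to a Fuchsian one and obtain a trajectory which lands on the transition. We apply this scheme to the characteristic field. The resulting trajectory leaves $\Sigma\cap\{\theta=0\}$ with a fractional power, and we prove that its projection is minimizing for every metric. The minimality proofs develop an idea of \cite{LS}: a competitor can move backwards only for a time controlled by its excess of length. We do not decide whether minimizers are always $C^1$.

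Section~\ref{sec:nf} defines nondegenerate transition points and gives the normal form. In Section~\ref{sec:abn} we construct the abnormal extremal, and Section~\ref{sec:len} contains a general inequality for the length. In Section~\ref{sec:min} we prove that the extremal is a minimizer of exact class $C^{1,1/2}$ (Proposition~\ref{pro:main}), and we deduce stability and genericity. In Section~\ref{sec:hol} we obtain every exponent $\al\in(0,1)$ (Proposition~\ref{pro:hol}).

\section{Normal form}\label{sec:nf}

\subsection{Notation and definitions}

We write $\ell$ for the length of a horizontal curve. A curve is of \emph{exact class} $C^{1,\al}$ if its arclength parametrization is $C^{1,\al}$ but is not $C^{1,\beta}$ for any $\beta>\al$.

Give the letter $1$ the weight $1$ and the letter $2$ the weight $3/2$. The brackets of weight less than $11/2$ are spanned by
\begin{equation}\label{eq:seven}
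X_1,\quad X_2,\quad X_{12},\quad X_{112},\quad X_{212},\quad X_{1112},\quad X_{1212},
\end{equation}
and those of weight $11/2$ by $X_{2212}$ and $X_{11112}$.

\begin{definition}\label{dfn:tr}\rm
A covector $\bar\la\in T^*_{\bar q}M$ is a \emph{nondegenerate transition point} if, for some frame, it annihilates the seven vectors \eqref{eq:seven} and
\begin{equation}\label{eq:nondeg}
h_{2212}(\bar\la)\neq0,\qquad h_{11112}(\bar\la)\neq0.
\end{equation}
\end{definition}

Thus $\bar\la\in\Sigma$, the matrix $S$ has rank one, and $X_1(\bar q)$ gives its kernel. The definition does not involve the metric.

\begin{lem}\label{lem:frame}
If these conditions hold for $X_1,X_2$, they hold for every frame $X_1',X_2'$ such that $X_1'(\bar q)$ is proportional to $X_1(\bar q)$.
\end{lem}
\begin{proof}
Write $X_1'=aX_1+bX_2$, $X_2'=cX_1+dX_2$ with $b(\bar q)=0$, and expand $X_I'$ by the Leibniz rule. In each term some letters are spent in differentiating coefficients, and the others form a bracket of $X_1,X_2$. A factor $c$ lowers the weight of this bracket by $1/2$. A factor $b$ raises it by $1/2$, but it vanishes at $\bar q$ unless a letter, of weight at least $1$, is spent on it. Hence at $\bar q$ the vector $X_I'$ equals $a^id^jX_I$ modulo brackets of lower weight, where $i,j$ count the letters $1,2$ in $I$. Since $ad\neq0$ at $\bar q$, the assertion follows.
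\end{proof}

\subsection{Coordinates at a transition point}

\begin{prop}\label{pro:nf}
Let $\bar\la$ be a nondegenerate transition point. After multiplying $g$ by a positive constant and $\bar\la$ by a nonzero one, there are coordinates $(x,\zeta)\in\R^2\times\R^{n-2}$ centered at $\bar q$ in which $\Delta$ is spanned by
\begin{equation}\label{eq:Y}
Y_1=\dif_{x_1}+A(x,\zeta)\cdot\dif_\zeta,\qquad Y_2=\dif_{x_2},\qquad A(x_1,0,\zeta)=0.
\end{equation}
Moreover $Y_1,Y_2$ are orthonormal at $\bar q$, we have $\bar\la=\bar p\cdot d\zeta$, and the function $\Phi(x)=\bar p\cdot\dif_{x_2}A(x,0)$ satisfies
\begin{equation}\label{eq:Phi}
\Phi=x_2^2-x_1^3+O(x_1^4+x_1^2|x_2|+|x_1|x_2^2+|x_2|^3).
\end{equation}
\end{prop}
\begin{proof}
By Lemma~\ref{lem:frame} we may take $X_1,X_2$ orthonormal. Let $\Psi(\zeta)$ parametrize a submanifold of codimension two through $\bar q$ transversal to $\Delta$, and use the coordinates $(x,\zeta)\mapsto e^{x_2X_2}e^{x_1X_1}\Psi(\zeta)$. Then $X_2=\dif_{x_2}$, and $X_1=\dif_{x_1}$ on $x_2=0$. So $\Delta$ has a frame \eqref{eq:Y} which agrees with $X_1,X_2$ at $\bar q$, and Lemma~\ref{lem:frame} applies to it.

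We have $Y_{12}=-\dif_{x_2}A\cdot\dif_\zeta$. On the hypersurface $x_2=0$ the operator ${\rm ad}\,Y_1$ acts on fields of the form $V\cdot\dif_\zeta$ as $\dif_{x_1}$. Therefore, for the frame $Y_1,Y_2$, the values at $\bar\la$ of
\[
h_{12},\ h_{112},\ h_{212},\ h_{1112},\ h_{1212},\ h_{2212},\ h_{11112}
\]
are the values at $0$ of $-\Phi,-\Phi_1,-\Phi_2,-\Phi_{11},-\Phi_{12},-\Phi_{22},-\Phi_{111}$. Here and below, indices on $\Phi$ denote derivatives in $x_1,x_2$. It follows that $\Phi=c_2x_2^2+c_3x_1^3$ modulo the remainder in \eqref{eq:Phi}, with $c_2c_3\neq0$. It remains to substitute $x_1=\rho x_1'$, $x_2=|\rho|x_2'$ with $\rho=-c_2/c_3$, and to rescale $g$ and $\bar p$.
\end{proof}

\section{Abnormal extremals issuing from the transition}\label{sec:abn}

In the coordinates of Proposition~\ref{pro:nf} a curve is horizontal if and only if $d\zeta=A\,dx_1$. Put
\[
H(x,\zeta,p)=p\cdot A(x,\zeta),\qquad F=\dif_{x_2}H,\qquad
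B=\dif_{x_2}A(0),\qquad c=\dif_\zeta F(0,0,\bar p).
\]

\begin{prop}\label{pro:abn}
There are $\ga(t),\zeta(t),p(t)$, smooth functions of $\sqrt t$ for $0\leq t\leq t_0$, such that along $x=(t,\ga(t))$
\begin{equation}\label{eq:abn}
\zeta'=A,\qquad p'=-\dif_\zeta H,\qquad F=0,
\end{equation}
and
\begin{equation}\label{eq:asym}
\ga(t)=t^{3/2}+O(t^2),\qquad |\zeta(t)|+|p(t)-\bar p|=O(t^{5/2}).
\end{equation}
\end{prop}
\begin{proof}
Along a solution of the first two equations in \eqref{eq:abn} we have $dF/dt=G+F_2\ga'$, where
\[
G=F_1+\dif_\zeta F\cdot A-\dif_pF\cdot\dif_\zeta H .
\]
Since $A$ vanishes on $x_2=0$, we have $A=x_2\dif_pF+O(x_2^2)$ and $\dif_\zeta H=x_2\dif_\zeta F+O(x_2^2)$. Hence $G=F_1+O(x_2^2)$.

We replace $F=0$ by $\ga'=-G/F_2$ and introduce new unknowns by
\[
t=r^2,\qquad \ga=r^3\Gamma,\qquad (\zeta,p-\bar p)=r^5Z.
\]
By \eqref{eq:Phi} one has $G=-3r^4+O(r^5)$ and $F_2=2r^3\Gamma+O(r^4)$. With $D=r\,d/dr$ the system becomes
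\begin{equation}\label{eq:fuchs}
\begin{split}
D\Gamma&=-3\Gamma+3/\Gamma+rR_1(r,\Gamma,Z),\\
DZ&=-5Z+2\Gamma\,(B,-c)+rR_2(r,\Gamma,Z),
\end{split}
\end{equation}
where $R_1,R_2$ are smooth for $r$ near $0$ and $\Gamma$ near $1$.

Add the equation $Dr=r$. The resulting autonomous system has the equilibrium $r=0$, $\Gamma=1$, $Z=\frac25(B,-c)$. Its eigenvalues are $1$, $-6$ and $-5$, the last one multiple. The unstable manifold is therefore a smooth curve, and it is a graph over $r$. This gives a smooth solution $\Gamma(r),Z(r)$ of \eqref{eq:fuchs}, and \eqref{eq:asym} holds. Along this solution $F$ is constant and tends to $\Phi(0)=0$ as $t\to0$. Thus $F=0$.
\end{proof}

The horizontal curve
\begin{equation}\label{eq:q}
q(t)=(t,\ga(t),\zeta(t)),\qquad 0\leq t\leq T,
\end{equation}
is of exact class $C^{1,1/2}$ for small $T>0$. Indeed $q$ and its arclength are $C^{1,1/2}$ functions of the coordinate $x_1=t$, while $\ga'(t)=\frac32\sqrt t+O(t)$.

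For $t<0$ we set $\ga=0$, $\zeta=0$, $p=\bar p$. The extended functions are $C^1$ and still satisfy the first two equations of \eqref{eq:abn}.

\section{Length lemma}\label{sec:len}

The following setting covers both of the remaining sections. Let $(x,\zeta)$ be coordinates such that $dx_1,dx_2$ are independent on $\Delta$, and write $g=\sum g_{ij}\,dx_idx_j$ with $g_{ij}(0)=\delta_{ij}$. Let $q(t)=(t,\ga(t),\zeta(t))$ be a $C^1$ horizontal curve, defined for $|t|\le t_0$, with $q(0)=0$ and $\ga'(0)=0$. Let $I$ be $[0,T]$ or $[-T,T]$.

A \emph{competitor} is a horizontal curve $\tilde q=(x,\tilde\zeta)$ in $M$ with the same endpoints as $q|_I$ and with $\ell(\tilde q)\leq\ell(q|_I)$. For small $T$ it stays at distance $O(T)$ from the origin. We parametrize it by the Euclidean arclength $s\in[0,L]$ of its projection $x$, so that $L=O(T)$. Put
\begin{gather*}
v=\dot x,\qquad y=x_2-\ga(x_1),\qquad \eta=\tilde\zeta-\zeta(x_1),\\
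e(t)=\frac{(1,\ga'(t))}{\sqrt{1+\ga'(t)^2}},\qquad E=\int_0^L|v-e(x_1)|^2ds .
\end{gather*}
The functions $y$ and $\eta$ vanish at $s=0$ and $s=L$, and $E\leq4L$. If $E=0$, then $\tilde q$ is a reparametrization of $q|_I$.

From now on $C$ denotes constants, and $o(1)$ quantities tending to $0$ with $T$, both uniformly over all competitors. Since $1-v_1=\frac12|v-(1,0)|^2$ and $\dot y=(v-e)\cdot(-\ga',1)$, we have
\begin{equation}\label{eq:basic}
0\leq1-v_1\leq|v-e|^2+o(1),\qquad \int_0^L\dot y^2ds\leq(1+o(1))E,\qquad |\dot y|\leq2.
\end{equation}
Let $a(t)=a_1dx_1+a_2dx_2$ be the covector $g(e(t),\cdot)/|e(t)|_g$, with $g$ evaluated at $q(t)$.

\begin{lem}\label{lem:len}
Every competitor satisfies
\[
\ell(\tilde q)-\ell(q|_I)\geq\Big(\frac12-o(1)\Big)E+\int_0^La_2(x_1)\dot y\,ds-C\int_0^L(|y|+|\eta|)\,ds .
\]
The last term can be omitted if the $g_{ij}$ are constant.
\end{lem}
\begin{proof}
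Replacing $g_{ij}(\tilde q)$ by $g_{ij}(q(x_1))$ changes the norm of $v$ by at most $C(|y|+|\eta|)$. For the latter metric, which is $o(1)$-close to the Euclidean one,
\[
|v|_g-a(v)=\frac{|v|_g}2\,\Big|\frac v{|v|_g}-\frac e{|e|_g}\Big|_g^2\geq\Big(\frac12-o(1)\Big)|v-e|^2 .
\]
Finally $a(v)=|q'(x_1)|_g\,\dot x_1+a_2\dot y$, and the first term has integral $\ell(q|_I)$.
\end{proof}

\section{Minimality}\label{sec:min}

\begin{prop}\label{pro:main}
Let $\bar\la\in T^*_{\bar q}M$ be a nondegenerate transition point of $\Delta$, and let $g$ be any metric on $\Delta$. For small $T>0$ the curve \eqref{eq:q} is, up to parametrization, the unique minimizer between its endpoints. In particular $\bar q$ is the initial point of a minimizer of exact class $C^{1,1/2}$.
\end{prop}

\begin{cor}\label{cor:ex}
There are minimizers of exact class $C^{1,1/2}$ in the free Carnot group of rank two and step five, and in $\R^3$ with the orthonormal frame
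\[
X_1=\dif_{x_1}+(x_2^3/3-x_1^3x_2)\dif_\zeta,\qquad X_2=\dif_{x_2}.
\]
In the latter case one is given by $(t,t^{3/2},-\frac4{33}t^{11/2})$, $0\leq t\leq T$, with $T$ small.
\end{cor}
\begin{proof}
In the free group the vectors \eqref{eq:seven}, $X_{2212}$ and $X_{11112}$ are linearly independent, so a nondegenerate transition point exists. The frame on $\R^3$ is in normal form with $F=p\,(x_2^2-x_1^3)$.
\end{proof}

The step five cannot be lowered, since minimizers in Carnot groups of rank two and step at most four are smooth \cite{LM}.

\begin{cor}\label{cor:stable}
For every $n\geq4$ there is a bracket generating rank two distribution on $\R^n$ such that every sufficiently $C^4$-close distribution, with any metric, has a minimizer of exact class $C^{1,1/2}$.
\end{cor}
\begin{proof}
Take the frame \eqref{eq:Y} with
\[
A^1=x_2^3/3-x_1^3x_2+x_2\zeta_2,\qquad A^2=x_1x_2,\qquad A^j=x_2^{j+1}\quad(3\leq j\leq n-2).
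\]
Modulo the fields $\dif_{\zeta_j}$ with $j\geq3$ one finds
\begin{gather*}
Y_{12}=-(x_2^2-x_1^3+\zeta_2)\dif_{\zeta_1}-x_1\dif_{\zeta_2},\qquad
Y_{112}=3x_1^2\dif_{\zeta_1}-\dif_{\zeta_2},\qquad Y_{212}=-2x_2\dif_{\zeta_1},\\
Y_{1112}=(6x_1+x_2)\dif_{\zeta_1},\qquad Y_{1212}=0,\qquad Y_{2212}=-2\dif_{\zeta_1},\qquad Y_{11112}=6\dif_{\zeta_1}.
\end{gather*}
The fields $\dif_{\zeta_j}$, $j\geq3$, are obtained from the brackets $({\rm ad}\,Y_2)^{j+1}Y_1$. So the distribution is bracket generating, and $\bar\la=d\zeta_1$ at the origin is a nondegenerate transition point.

Let $(\xi,p)$ be dual to $(x,\zeta)$. Modulo the $dp_j$ with $j\geq3$, the differentials of $h_1,h_2,h_{12},h_{112},h_{212},\theta$ at $\bar\la$ are
\[
d\xi_1,\quad d\xi_2,\quad -d\zeta_2,\quad -dp_2,\quad -2dx_2,\quad -2(6dx_1+dx_2).
\]
They are independent. Hence for a $C^4$-close frame $X_1,X_2$ these six functions have a common zero near $\bar\la$. At this zero the kernel of $S$ is spanned by $(1,\ep)$ with $\ep$ small. The frame $X_1+\ep X_2,\ X_2$ then satisfies Definition~\ref{dfn:tr}, because \eqref{eq:nondeg} is an open condition.
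\end{proof}

\begin{cor}\label{cor:gen}
Let $n\geq8$. For a residual set of rank two distributions on $M$ in the Whitney $C^\infty$ topology, there is an open dense subset of $M$ each point of which is, for every metric, the initial point of a minimizer of exact class $C^{1,1/2}$.
\end{cor}
\begin{proof}
Suppose that at a point $\bar q$ the vectors \eqref{eq:seven} together with $X_{2212}$ are independent, and that the same holds with $X_{11112}$ in place of $X_{2212}$. Then some covector at $\bar q$ annihilates \eqref{eq:seven} and satisfies \eqref{eq:nondeg}.

This assumption is a Zariski open condition on the $4$-jet of the frame. It holds at the origin for the frame \eqref{eq:Y} with
\[
A=(x_2,\ x_1x_2,\ x_2^2,\ x_1^2x_2,\ x_1x_2^2,\ x_2^3+x_1^3x_2,\ 0,\dots,0).
\]
So for each fixed $\bar q$ it holds, in some frame, for an open dense set of distributions. It is also open in $\bar q$. Intersect over a countable dense set of points $\bar q$.
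\end{proof}

We turn to the proof of Proposition~\ref{pro:main}. Let $\tilde q$ be a competitor with $I=[0,T]$ and suppose that $E>0$. Define
\[
\tau^2=\max\Big(E,\int_0^L\dot y^2ds\Big),\qquad \sigma=s+\tau,\qquad
Q=\tau^{11/2}+\int_0^L\sigma^{3/2}y^2ds .
\]
By \eqref{eq:basic} we have $\tau^2=(1+o(1))E$ and $\sigma=o(1)$. Moreover
\begin{equation}\label{eq:pt}
|y|\leq\min(2s,\tau\sqrt s)\leq\sigma^{3/2},\qquad (1-o(1))s-E\leq x_1\leq s .
\end{equation}
In particular $x_1<0$ is possible only for $s\leq2E$. We write $b_+=\max(b,0)$.

\subsection{The endpoint constraint}

\begin{lem}\label{lem:con}
One has $\displaystyle\int_0^L\Big(s^{3/2}y^2+\frac13y^3\Big)ds=o(1)Q$.
\end{lem}
\begin{proof}
Evaluate $\ga,\zeta,p$ at $x_1(s)$. By the first two equations of \eqref{eq:abn},
\[
\frac d{ds}(p\cdot\eta)=\mathcal R\,v_1,\qquad
\mathcal R=H(x_1,\ga+y,\zeta+\eta,p)-H-\dif_\zeta H\cdot\eta ,
\]
where the last two terms are taken at $(x_1,\ga,\zeta,p)$. Since $\eta(0)=\eta(L)=0$, we obtain
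\begin{equation}\label{eq:id}
\int_0^L\mathcal R\,v_1\,ds=0 .
\end{equation}
At the point $(x_1,\ga,\zeta,p)$, formulas \eqref{eq:Phi} and \eqref{eq:asym} give
\[
F_2=2(x_1)_+^{3/2}+O(x_1^2),\qquad F_{22}=2+O(|x_1|).
\]
Also $F=0$ for $x_1\geq0$ and $F=O(|x_1|^3)$ for $x_1<0$. Taylor's formula and \eqref{eq:pt} now yield
\begin{equation}\label{eq:taylor}
\mathcal R=(x_1)_+^{3/2}y^2+\tfrac13y^3+(c\cdot\eta)\,y+O\big(s^2y^2+s|y||\eta|+|\eta|^2\big)+Fy .
\end{equation}
The term $Fy$ is $O(s^4)$ and is supported in $s\leq2E$. Its integral is $O(E^5)=o(1)Q$. The integral of $s^2y^2$ is also $o(1)Q$.

\emph{The terms containing $\eta$.} We have
\begin{equation}\label{eq:deta}
\dot\eta=\big(By+O(s|y|+|\eta|)\big)v_1 .
\end{equation}
Apply Gronwall's lemma backwards from $s=L$, and then the Cauchy--Schwarz inequality:
\begin{equation}\label{eq:eta}
|\eta(s)|\leq C\int_s^L|y|\leq C\sigma^{-1/4}\sqrt Q .
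\end{equation}
Since $\int_0^L\sigma^{3/4}|y|\,ds\leq\sqrt{LQ}$ and $\int_0^L\sigma^{-1/2}ds\leq2\sqrt L$, the integrals of $s|y||\eta|$ and of $|\eta|^2$ are $o(1)Q$.

Next put $w(s)=\int_0^sy\,v_1$. Integrating \eqref{eq:deta} forwards from $s=0$ and using \eqref{eq:eta} gives
\begin{equation}\label{eq:etaw}
\eta-Bw=O(\sigma^{3/4}\sqrt Q).
\end{equation}
Therefore
\[
\int_0^L(c\cdot\eta)\,y\,v_1\,ds=\tfrac12(c\cdot B)\,w(L)^2+o(1)Q .
\]
If $B=0$, the first term on the right vanishes. If $B\neq0$, then \eqref{eq:etaw} at $s=L$ gives $w(L)^2=o(1)Q$. In both cases \eqref{eq:id} and \eqref{eq:taylor} imply
\begin{equation}\label{eq:mid}
\int_0^L\Big((x_1)_+^{3/2}y^2+\frac13y^3\Big)v_1\,ds=o(1)Q .
\end{equation}

\emph{Removal of $v_1$ and $x_1$.} The expression in parentheses in \eqref{eq:mid} is $O(\sigma^{3/2}y^2)$. By \eqref{eq:basic}, replacing $v_1$ by $1$ causes an error of at most
\[
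o(1)Q+CE\sup\sigma^{3/2}y^2 .
\]
Fix $s$. Since $|\dot y|\leq2$ and $y(L)=0$, the interval $[s,s+|y(s)|/4]$ lies in $[0,L]$, and $|y|\geq|y(s)|/2$ on it. Thus $\sigma^{3/2}|y(s)|^3\leq16Q$, and
\[
\sigma^{3/2}y(s)^2\leq\sigma^{1/2}(16Q)^{2/3}=o(1)Q^{2/3}.
\]
As $E\leq\tau^2\leq Q^{1/3}$, the error is $o(1)Q$. Finally \eqref{eq:pt} gives $(x_1)_+^{3/2}-s^{3/2}=o(1)\sigma^{3/2}$, which completes the proof.
\end{proof}

\begin{lem}\label{lem:Q}
For small $T$,
\[
Q\leq C\tau^{11/2},\qquad \int_0^Ls^{3/2}y_+^2\,ds\leq\frac{\tau^{11/2}}{400}.
\]
\end{lem}
\begin{proof}
For $s\geq\tau$ we have $|y|\leq s^{3/2}$, so the integrand in Lemma~\ref{lem:con} is at least $\frac23s^{3/2}y^2$. On $s\leq\tau$ the integral of $\sigma^{3/2}y^2+|y|^3$ is $O(\tau^{11/2})$ by \eqref{eq:pt}. Hence $Q\leq C\tau^{11/2}+o(1)Q$, which is the first assertion.

Where $y>0$ the integrand is at least $s^{3/2}y^2$. Where $y<0$ its negative is
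\[
y^2(|y|/3-s^{3/2})\leq\tau^2s\,(\tau\sqrt s/3-s^{3/2})_+ .
\]
Consequently
\[
\int_0^Ls^{3/2}y_+^2\,ds\leq\int_0^{\tau/3}\tau^2s\Big(\frac{\tau\sqrt s}3-s^{3/2}\Big)ds+o(1)\tau^{11/2}
=\Big(\frac4{35}\,3^{-7/2}+o(1)\Big)\tau^{11/2}.
\]
The constant is $0.00244\ldots<1/400$.
\end{proof}

\subsection{Comparison of lengths}

We estimate the terms in Lemma~\ref{lem:len}. By \eqref{eq:eta} and Lemma~\ref{lem:Q},
\begin{equation}\label{eq:low}
\int_0^L(|y|+|\eta|)\,ds\leq C\tau^{-1/4}\sqrt Q\leq C\tau^{5/2}=o(1)\tau^2 .
\end{equation}
Since $g_{ij}(q(t))=\delta_{ij}+O(|t|)$, we have $a_2(t)=\frac32\sqrt{t_+}+O(|t|)$. For $t\geq0$ this is a smooth function of $\sqrt t$, so
\[
a_2'(t)=\tfrac34t^{-1/2}+O(1),\qquad t>0.
\]

Let $s_0=\min(\tau/16,L)$. For $\tau/16\leq s\leq L$ we have $x_1=(1+o(1))s$ by \eqref{eq:pt}. Integration by parts on $[s_0,L]$ gives
\[
\int_0^La_2(x_1)\dot y\,ds=\int_0^{s_0}\big(a_2(x_1(s))-a_2(x_1(s_0))\big)\dot y\,ds-\int_{s_0}^La_2'(x_1)\,y\,v_1\,ds=:J_1-J_2 .
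\]
On $[0,s_0]$ we have $|x_1|\leq s_0$, hence
\[
|J_1|\leq\Big(\frac32+o(1)\Big)\sqrt{s_0}\cdot\tau\sqrt{s_0}\leq\Big(\frac3{32}+o(1)\Big)\tau^2 .
\]
If $s_0=L$ then $J_2=0$. Otherwise $a_2'(x_1)=(\frac34+o(1))s^{-1/2}$ on $[s_0,L]$. By \eqref{eq:basic} the set $\{v_1<0\}$ has measure at most $2E$. Since $s^{-1/2}|y|\leq\tau$, this set contributes $O(\tau^3)$ to $J_2$. Elsewhere $yv_1\leq y_+$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:Q},
\[
\frac34\int_{s_0}^Ls^{-1/2}y_+\,ds\leq\frac34\cdot\frac{\tau^{11/4}}{20}\Big(\frac23s_0^{-3/2}\Big)^{1/2}
=\frac3{10}\sqrt{\frac23}\;\tau^2<\frac{\tau^2}4 .
\]
Thus $J_2\leq(\frac14+o(1))\tau^2$. Together with \eqref{eq:low}, Lemma~\ref{lem:len} now gives
\[
\ell(\tilde q)-\ell(q|_I)\geq\Big(\frac12-\frac3{32}-\frac14-o(1)\Big)\tau^2=\Big(\frac5{32}-o(1)\Big)\tau^2 .
\]
For small $T$ this is positive, contrary to the definition of a competitor. Hence $E=0$, and Proposition~\ref{pro:main} is proved.\qed

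\section{Small H\"older exponents}\label{sec:hol}

In Section~\ref{sec:abn} the exponent $3/2$ was imposed by the normal form. We now let the exponent be a parameter, by building the Fuchsian equation $t\ga'=\mu\ga$ into the distribution.

Let $k\geq0$ be an integer, $0<\al<1$ and $\mu=1+\al$. On $\R^{k+4}$, with coordinates $(x_1,x_2,w_0,\dots,w_k,z)$, take the orthonormal frame
\begin{equation}\label{eq:chain}
X_1=\dif_{x_1}+\sum_{j=0}^{k-1}w_{j+1}\dif_{w_j}-\mu x_2\dif_{w_k}+w_0^2\dif_z,\qquad
X_2=\dif_{x_2}+x_1\dif_{w_k}.
\end{equation}
Since $X_{12}=(1+\mu)\dif_{w_k}$, it is bracket generating. Horizontal curves satisfy
\begin{equation}\label{eq:hor}
dw_k=x_1dx_2-\mu x_2dx_1,\qquad dw_j=w_{j+1}dx_1\quad(j<k),\qquad dz=w_0^2dx_1 .
\end{equation}
For $k=0$ and the excluded value $\mu=1$ this is, up to scaling, the structure that Agrachev and Gauthier proposed as a test for corners, see \cite{Mt2}. For $c_\pm\in[-1,1]$ consider the horizontal curve
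\begin{equation}\label{eq:qc}
q(t)=(t,\ga(t),0,\dots,0),\qquad \ga(t)=c_\pm|t|^\mu\quad\text{for }\pm t\geq0 .
\end{equation}

\begin{prop}\label{pro:hol}
Assume $(2k+2)\al\geq1$. There is $T>0$ such that, for all $c_\pm\in[-1,1]$, the restriction of \eqref{eq:qc} to $[-T,T]$ is, up to parametrization, the unique minimizer between its endpoints.
\end{prop}

\begin{cor}\label{cor:hol}
For every $0<\al<1$ there is a Carnot group of rank two containing a minimizer of exact class $C^{1,\al}$ which is smooth except at one interior point. In particular there is no $\beta>0$ such that all sub-Riemannian minimizers are $C^{1,\beta}$.
\end{cor}
\begin{proof}
Choose $k$ with $(2k+2)\al\geq1$ and take $c_-=0$, $c_+=1$. Then \eqref{eq:qc} has the stated regularity. Give $x_1,x_2$ the weight $1$, give $w_j$ the weight $k+2-j$ and $z$ the weight $2k+5$. The fields \eqref{eq:chain} are complete and homogeneous of degree $-1$, so they generate a stratified Lie algebra, of step $2k+5$.

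In the corresponding group consider the horizontal curve with the same control as $q$. It has the same length and the same regularity as $q$. Two controls with the same endpoint in the group have the same endpoint in $\R^{k+4}$. Hence this curve is a minimizer.
\end{proof}

To prove Proposition~\ref{pro:hol}, let $\tilde q$ be a competitor with $I=[-T,T]$, and suppose that $E>0$. We use the notation of Section~\ref{sec:len}. Along $\tilde q$ the functions $w_j$ and $z$ vanish at $s=0$ and $s=L$. All constants below are uniform in $c_\pm$.

\begin{lem}\label{lem:w}
One has $\displaystyle\int_0^Lw_0^2\,ds\leq CT^2E^{2k+3}$.
\end{lem}
\begin{proof}
By \eqref{eq:hor} we have $\int w_0^2v_1\,ds=0$. Therefore \eqref{eq:basic} gives
\[
\int w_0^2\,ds=\int w_0^2(1-v_1)\,ds\leq E\sup w_0^2+o(1)\int w_0^2\,ds .
\]
We may assume that the $w_j$ are not all identically zero. Let $\rho>0$ be the least number such that $|w_j|\leq T\rho^{k+1-j}$ on $[0,L]$ for all $j$. Then
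\begin{equation}\label{eq:up}
\int w_0^2\,ds\leq2ET^2\rho^{2k+2},
\end{equation}
and it suffices to prove that $\rho\leq CE$.

Choose $j_*$ and $s_*$ with $|w_{j_*}(s_*)|=T\rho^{k+1-j_*}$. For $s>L$ extend the $w_j$ by $0$ and $v_1$ by $1$. For $0\leq r\leq1$ put
\[
W_j(r)=\frac{w_j(s_*+\rho r)}{T\rho^{k+1-j}},\qquad V(r)=v_1(s_*+\rho r).
\]
Since $|\dot w_k|\leq CT$ by \eqref{eq:hor}, we have
\[
|W_j|\leq1,\qquad |V|\leq1,\qquad W_j'=VW_{j+1}\ \ (j<k),\qquad |W_k'|\leq C,\qquad |W_{j_*}(0)|=1 .
\]
There is $\delta>0$, depending only on $k$ and $C$, such that for all such functions
\[
\int_0^1(1-V)\,dr\leq\delta\quad\Longrightarrow\quad\int_0^1W_0^2\,dr\geq\delta .
\]
Otherwise the Arzel\`a--Ascoli theorem would give a limit with $W_0=0$ and $W_j'=W_{j+1}$ for $j<k$. All the $W_j$ would then vanish, which contradicts $\max_j|W_j(0)|=1$.

By \eqref{eq:basic}, $\int_0^1(1-V)\,dr\leq E/\rho+o(1)$. So for small $T$ either $\rho\leq2E/\delta$, or $\int w_0^2\,ds\geq\delta T^2\rho^{2k+3}$. In the second case \eqref{eq:up} gives $\rho\leq2E/\delta$ as well.
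\end{proof}

\begin{lem}\label{lem:lin}
For small $T$ one has $\displaystyle\Big|\int_0^La_2(x_1)\dot y\,ds\Big|\leq\frac E4$.
\end{lem}
\begin{proof}
Apply \eqref{eq:basic} between the first and the last time at which $|x_1|\leq R$. This gives
\begin{equation}\label{eq:strip}
{\rm meas}\,\{s:\ |x_1(s)|\leq R\}\leq C(R+E).
\end{equation}
Fix a small $\ep>0$, to be chosen below, and define $\tau$ by $\tau^{1+2\al}=\ep^2E$. For small $T$ we have $E^\al\leq\ep$, that is $\tau\geq E$.

Here $a_2=\ga'/\sqrt{1+\ga'^2}$, so $|a_2^{(j)}(t)|\leq C_j|t|^{\al-j}$ for $0<|t|\leq1$. Let $\varphi$ be a smooth function equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$, and put $b(t)=\varphi(t/\tau)a_2(t)$. By \eqref{eq:basic} and \eqref{eq:strip},
\begin{equation}\label{eq:in}
\Big|\int_0^L(a_2-b)(x_1)\,\dot y\,ds\Big|\leq C\tau^{\al+1/2}\sqrt E=C\ep E ,
\end{equation}
with $C$ independent of $\ep$.

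To treat $b$, define
\[
\chi(t)=\mu\int_0^1r^{\mu-1}b(rt)\,dr .
\]
This function is smooth and vanishes on $[-\tau,\tau]$. It satisfies $\chi+t\chi'/\mu=b$, and $|\chi^{(j)}(t)|\leq C_j|t|^{\al-j}$ with constants independent of $\tau$. Since $t\ga'=\mu\ga$, the first equation of \eqref{eq:hor} reads $dw_k=x_1dy-\mu y\,dx_1$. Hence along $\tilde q$
\[
b(x_1)\,dy=d\big(\chi(x_1)y\big)+\frac1\mu\,\chi'(x_1)\,dw_k .
\]
We integrate by parts $k+1$ times, using \eqref{eq:hor}. There are no boundary terms, and we obtain
\[
\int_0^Lb(x_1)\dot y\,ds=\frac{(-1)^{k+1}}\mu\int_0^L\chi^{(k+2)}(x_1)\,w_0\,v_1\,ds .
\]
A dyadic decomposition of $\{|x_1|\geq\tau\}$ and \eqref{eq:strip} show that the $L^2(ds)$ norm of $\chi^{(k+2)}(x_1)$ is at most $C\tau^{\al-k-3/2}$. By Lemma~\ref{lem:w},
\begin{equation}\label{eq:out}
\Big|\int_0^Lb(x_1)\dot y\,ds\Big|\leq CT\,E^{k+3/2}\tau^{\al-k-3/2}=C_\ep T\,E^{\frac{(2k+4)\al}{1+2\al}} .
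\end{equation}
The last exponent is at least $1$ precisely when $(2k+2)\al\geq1$. Since $E\leq1$, the right side of \eqref{eq:out} is at most $C_\ep TE$. Now choose $\ep$ so that \eqref{eq:in} is at most $E/8$, and then $T$ so that $C_\ep T\leq1/8$.
\end{proof}

The coefficients $g_{ij}$ are constant for the frame \eqref{eq:chain}. So Lemmas~\ref{lem:len} and~\ref{lem:lin} give
\[
\ell(\tilde q)-\ell(q|_I)\geq\Big(\frac14-o(1)\Big)E>0 ,
\]
contrary to the definition of a competitor. Hence $E=0$, and Proposition~\ref{pro:hol} is proved.\qed

\begin{remark}\rm
Fixing $c_-=0$ and letting $c_+$ vary, we get a continuum of minimizers which coincide for $t\leq0$ and branch at the origin. For $k=0$ the construction takes place in $\R^4$ and gives every exponent $1/2\leq\al<1$.
\end{remark}

\end{document}
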